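\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\subjclass[2020]{Primary: 20F05; Secondary: 20H05; 22E40; 19C09}
\keywords{Congruence subgroup, Chevalley group, Presentation, Steinberg group}

\begin{document}
\title[Relations of congruence subgroups]{The Number of Relations of Congruence Subgroups of Chevalley Groups}
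\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sury--Venkataramana and Lubotzky--Slutsky showed that finite index subgroups of $\SL_n(\Z)$ need very few generators. We settle the corresponding problem for relations, for all Chevalley groups of rank at least three over rings of integers. The least number of relations of the principal congruence subgroup of level $\fa$ is, up to a bounded error, the number of primes dividing $\fa$. A subgroup of index $v$ can be presented with $O((\log v/\log\log v)^2)$ relations, and this is sharp.
\end{abstract}
\maketitle

\section{Introduction}
Let $\cO$ be the ring of integers of a number field $K$, let $\Phi$ be a reduced irreducible root system of {\it rank at least three}, and let $G$ be the simply connected Chevalley group scheme of type $\Phi$. Put $\Lambda=G(\cO)$. The main examples are $\SL_n(\Z)$ for $n\geq4$ and $\Sp_{2g}(\Z)$ for $g\geq3$. For a non-zero ideal $\fa$ of $\cO$, let
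\[\Lambda(\fa)=\ker\big(G(\cO)\to G(\cO/\fa)\big)\]
be the {\it principal congruence subgroup}, and let $\omega(\fa)$ be the number of distinct prime ideals dividing $\fa$. Throughout, the word {\it bounded}, the symbol $O(\cdot)$ and the letters $c,C$ refer to positive constants that depend only on $\Phi$ and $K$.

By the Reidemeister--Schreier method, a subgroup of index $v$ in $\Lambda$ has a presentation with $O(v)$ generators and $O(v)$ relations. For generators this is far from the truth. Sury and Venkataramana \cite{SuV} proved that the principal congruence subgroups of $\SL_n(\Z)$, $n\geq3$, have boundedly many generators. Every non-uniform higher rank arithmetic group has a finite index subgroup with three generators \cite{ShV}, and two suffice for the finite index subgroups of $\SL_n(\Z)$ \cite{Me}. Lubotzky and Slutsky \cite{LSl} bounded the number of generators of a non-uniform higher rank lattice of covolume $v$ by $O(\log v)$, and in most simple Lie groups by $O(\log v/\log\log v)$.

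Much less has been known about relations. Gelander \cite{Ge} gave a bound that is linear in the covolume. The best improvement known to us comes from the rebuilding method of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}. For $\SL_n(\Z)$, $n\geq4$, it gives $o(v)$ relations along Farber sequences, and it saves a power of the level for principal congruence subgroups. These bounds are still at least a power of the index. We determine the true order of growth.

\begin{theorem}\label{principal}
Let $\fa$ be a non-zero ideal of $\cO$.
\begin{enumerate}
\item $\Lambda(\fa)$ has a presentation with at most $C$ generators and at most $\omega(\fa)+C$ relations.
\item Every presentation of $\Lambda(\fa)$, or of any finite index subgroup of $\Lambda(\fa)$, has at least $\omega(\fa)-C$ relations.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{general}
Every subgroup of index $v\geq16$ in $\Lambda$ has a presentation with at most $C\log v/\log\log v$ generators and at most $C(\log v/\log\log v)^2$ relations. There are subgroups of arbitrarily large index $v$ all of whose presentations have at least $c(\log v/\log\log v)^2$ relations.
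\end{theorem}

Thus the groups $\Lambda(\fp^e)$, for all primes $\fp$ and all $e$, have presentations with a bounded number of generators and relations. On the other hand, the theorems of \cite{ShV,Me} have no analogue for relations: along any cofinal chain of finite index subgroups, the least number of relations tends to infinity. Table \ref{table:bounds} summarizes the case $\Lambda=\SL_n(\Z)$, $n\geq4$.

\begin{table}[h]
\caption{Number of relations}\label{table:bounds}
\centering
{\small\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Subgroup & Earlier upper bound & This article\\ \hline
level $p^e$ & a power of $p^e$ & $O(1)$\\ \hline
level $m$ & a power of $m$ & $\omega(m)+O(1)$, sharp\\ \hline
index $v$ & $O(v)$; $o(v)$ on Farber sequences & $O((\log v/\log\log v)^2)$, sharp\\ \hline
\end{tabular}}
\end{table}

We share one tool with Singh \cite{Si}, who proved the arithmeticity of four hypergeometric monodromy groups. He finds a few elements that generate finite index subgroups of the root groups, and leaves the rest to the following theorem of Tits \cite{Ti}. We write $x_\alpha(a)$, $\alpha\in\Phi$, for the root elements of $G$.

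\begin{theorem}[Tits]\label{tits}
For every non-zero ideal $J$ of $\cO$, the elements $x_\alpha(a)$, with $\alpha\in\Phi$ and $a\in J$, generate a subgroup of finite index in $\Lambda$.
\end{theorem}

We need a version of this theorem which also accounts for the relations. For an ideal $I$ of a commutative ring $R$, let $\St(I)$ be the group with generators $x_\alpha(a)$, $\alpha\in\Phi$, $a\in I$, and relations
\begin{equation}\label{steinberg}
\begin{split}
x_\alpha(a)x_\alpha(b)&=x_\alpha(a+b),\\
[x_\alpha(a),x_\beta(b)]&=\prod_{i,j>0}x_{i\alpha+j\beta}(N_{\alpha\beta ij}a^ib^j)\qquad(\beta\neq\pm\alpha),
\end{split}
\end{equation}
where $[x,y]=xyx^{-1}y^{-1}$ and the $N_{\alpha\beta ij}$ are Chevalley's constants. For $I=R$ this is the Steinberg group. It is perfect, its image in $G(R)$ is denoted by $E(R)$, and the kernel is $K_2(R)$.

Let $R\oplus I$ be the ring with product $(r,a)(r',a')=(rr',ra'+r'a+aa')$. For an ideal $J$ of $\cO$ we have $G(\cO\oplus J)=\Lambda(J)\rtimes\Lambda$. Put
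\[N(J)=\ker\big(\St(\cO\oplus J)\to\St(\cO)\big).\]
The natural map $N(J)\to\Lambda(J)$ has image $E(J)$, the normal subgroup of $\Lambda$ generated by the $x_\alpha(J)$.

\begin{theorem}\label{lifting}
There is an integer $k\geq1$, depending only on $\Phi$ and $K$, such that for every non-zero $m\in\cO$ and $J=k!\,m^k\cO$, the map $N(J)\to\Lambda$ factors through $\St(m\cO)\to\Lambda$.
\end{theorem}

The proofs also use the following known results.

\begin{theorem}\label{known}\
\begin{enumerate}
\item[(a)] {\rm(\cite{vdK} in type $A$; completed in \cite{LSV})} For every commutative ring $R$, the group $K_2(R)$ is central in $\St(R)$.
\item[(b)] {\rm(\cite{CK,Ma,Ta})} There is $L$ such that every element of $\Lambda$ is a product of $L$ root elements $x_\alpha(r)$, $r\in\cO$.
\item[(c)] {\rm(\cite{BMS,Ma})} The map from the profinite completion $\widehat\Lambda$ to $G(\widehat\cO)$ is onto, and its kernel is finite, cyclic and central.
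\item[(d)] {\rm(from \cite[Theorem 12.2]{Fr})} Let $\ell$ be a prime not dividing $q$. Then $H^j(G(\F_q),\F_\ell)=0$ for $j=1,2$. The dimension of $H^3(G(\F_q),\F_\ell)$ is $1$ if $\ell\mid q^2-1$, and $0$ otherwise.
\end{enumerate}
\end{theorem}

For (d), the theorem quoted identifies the $\ell$-completion of $BG(\F_q)$ with the homotopy fixed points of Frobenius on the $\ell$-completion of $BG(\mathbb{C})$. The latter space is $3$-connected, and Frobenius acts on $\pi_4=\Z_\ell$ by $q^2$. So the former is $2$-connected with $\pi_3=\Z_\ell/(q^2-1)$.

\begin{rmk}
The strategy for Theorem \ref{principal} is as follows. The group $\St(m\cO)$ is glued from boundedly many nilpotent groups of bounded rank, so it has a bounded presentation. By Theorem \ref{lifting}, that presentation already implies all relations of the finite index subgroup $E(J)$, except those in the central kernel of $N(J)\to E(J)$. A cohomological computation shows that this kernel has at most $\omega(J)+C$ generators.
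\end{rmk}

\begin{rmk}
The assumption on the rank cannot be dropped. For an odd prime $p$, the level $p$ subgroup of $\SL_3(\Z)$ has cohomological dimension $3$, Euler characteristic $0$ and Betti numbers $b_1=0$, $b_3\geq p^3$ (cf. \cite{LeS}). It therefore needs at least $b_2\geq p^3-1$ relations, while its index is less than $p^8$. We do not treat non-split groups, and our constants are not explicit.
\end{rmk}

\begin{rmk}
Several ideas below are borrowed. Making root elements act on a Steinberg group of deep level by eliminating a root is due to Voronetsky \cite{Vo} (see also \cite{LSV}), who works with pro-groups. Lemmas \ref{elimination} and \ref{action} are variants of his results, which we prove in the form we need. Obtaining uniformity in the level by compactness goes back to Carter, Keller and Paige \cite{Mo}. The passage to Lie algebras in Lemma \ref{schur} follows Suslin and Wodzicki \cite{SW}. For $\SL_n$ with $n$ large, the contribution of $K$-theory to the homology of congruence subgroups, which lies behind our lower bound, is studied in \cite{Ca}.
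\end{rmk}

\section{Proof of Theorem \ref{lifting}}
Let $V$ be the Euclidean space spanned by $\Phi$. Let $\fg$ be the Lie algebra of $G$ over $\Q$, with Chevalley basis vectors $e_\alpha$ and coroots $h_\alpha=[e_\alpha,e_{-\alpha}]$.

For a linear form $\lambda$ on $V$, let $\U_\lambda(I)\subset G(R)$ be generated by the $x_\alpha(I)$ with $\lambda(\alpha)>0$. Each of its elements is uniquely a product of root elements in a fixed order. Hence the relations (\ref{steinberg}) among these roots present $\U_\lambda(I)$, and there is a canonical homomorphism $\iota:\U_\lambda(I)\to\St(I)$.

For $r\in R$, $a\in I$ and $\alpha\neq-\beta$, conjugation by $x_\beta(r)$ in $G(R)$ is given by
\begin{equation}\label{conj}
x_\alpha(a)\longmapsto\Big(\prod_{i,j>0}x_{i\beta+j\alpha}(N_{\beta\alpha ij}r^ia^j)\Big)x_\alpha(a),
\end{equation}
the product being empty if $\alpha=\beta$. We note three facts.

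\begin{rmk}\label{semidirect}
Suppose that $\St(R)$ acts on a group $M$, and that $f:\St(I)\to M$ is a homomorphism such that $x_\beta(r)$ acts on $f(x_\alpha(a))$ by (\ref{conj}) whenever $\alpha\neq-\beta$. Then $x_\alpha(r,a)\mapsto f(x_\alpha(a))\,x_\alpha(r)$ defines a homomorphism $\St(R\oplus I)\to M\rtimes\St(R)$. Indeed, each defining relation takes place in one of the groups $\U_\lambda(R\oplus I)=\U_\lambda(I)\rtimes\U_\lambda(R)$.
\end{rmk}

\begin{rmk}\label{span}
If $\Pi$ is a proper subspace of $V$, the roots outside $\Pi$ span $V$. Indeed, their span is stable under the reflections in the roots inside $\Pi$ and under the reflections in the roots outside $\Pi$. In particular, for a root $\beta\in\Pi$ there is a root $\delta\notin\Pi$ with $(\beta,\delta)>0$. So $\beta=\gamma+\delta$ with roots $\gamma,\delta\notin\Pi$.
\end{rmk}

\begin{rmk}
Let $\gamma$, $\delta$ and $\gamma+\delta$ be roots. The group generated by $x_\gamma(\Q)$ and $x_\delta(\Q)$ is nilpotent and divisible, so it is the exponential of the Lie algebra generated by $e_\gamma$ and $e_\delta$. Its commutator subgroup thus contains $x_{\gamma+\delta}(1)$. Applying diagonal automorphisms, we get $p_i,q_i\in\Q$, with $\sum p_i=\sum q_i=0$, such that
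\begin{equation}\label{word}
x_{\gamma+\delta}(bb')=\prod_i x_\gamma(p_ib)\,x_\delta(q_ib')
\end{equation}
for all $b,b'$ in any field of characteristic zero.
\end{rmk}

In Subsections \ref{sub:schur} and \ref{sub:action}, $R$ is an integral domain of characteristic zero and $I$ is a non-zero {\it deep} ideal. By this we mean that $I$ is a $\Q$-vector space and that every finite subset of $I$ lies in $tI$ for some non-zero $t\in I$. For $b,b'\in I$, the identity (\ref{word}) then holds in $\St(I)$, because it takes place in a group $\U_\lambda(I)$.

\subsection{The Schur multiplier at a deep level}\label{sub:schur}

\begin{lemma}\label{schur}
$H_2(\St(I),\Z)=0$.
\end{lemma}

\begin{proof}
The group $\U_\lambda(I)$ is nilpotent and uniquely divisible, with rational Lie algebra $\mathfrak{u}_\lambda=\bigoplus_{\lambda(\alpha)>0}e_\alpha\otimes I$. Intersections of these groups correspond to intersections of their Lie algebras, and so are generated by root subgroups. Let $X$ be the union of the bar constructions $B\U_\lambda(I)$ inside $BG(R)$. Then $\pi_1(X)=\St(I)$, and it suffices to show that $H_2(X,\Z)=0$.

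The reduced integral homology of a uniquely divisible nilpotent group is a $\Q$-vector space, and its rational bar complex is naturally quasi-isomorphic to the Chevalley--Eilenberg complex of its Lie algebra \cite[\S5]{SW}. By Mayer--Vietoris, $H_2(X,\Z)=H_2(\cC)$, where
\[\cC=\sum_\lambda{\textstyle\bigwedge}\mathfrak{u}_\lambda\ \subset\ {\textstyle\bigwedge}(\fg\otimes_\Q I).\]
Thus $\cC_j$ is spanned by the products $e_{\beta_1}a_1\wedge\dots\wedge e_{\beta_j}a_j$ whose roots lie in an open half space. We normalize $\partial(y\wedge z)=[y,z]$, and write $\equiv$ for congruence modulo $\partial\cC_3$. The adjoint action $\theta$ commutes with $\partial$, and in degree two it satisfies $\theta(x)w=\partial(x\wedge w)+x\wedge\partial w$.

Let $w=e_\beta b\wedge e_\gamma b'$ with $\beta\neq-\gamma$, and let $\delta$ be a root outside the span of $\beta,\gamma$. Given $a\in I$, write $a=a'a''$ with $a',a''\in I$, and put $x=e_\delta a'$, $x'=e_{-\delta}a''$. The terms of $x\wedge\theta(x')w$ have roots $(\delta,\beta-\delta,\gamma)$ or $(\delta,\beta,\gamma-\delta)$, so they lie in $\cC_3$. The same holds for $x'\wedge\theta(x)w$. Expanding $\theta([x,x'])w=\theta(x)\theta(x')w-\theta(x')\theta(x)w$, we obtain
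\begin{equation}\label{cartan}
\begin{split}
\beta(h_\delta)\,e_\beta ab\wedge e_\gamma b'&+\gamma(h_\delta)\,e_\beta b\wedge e_\gamma ab'\\
&\equiv x\wedge[x',\partial w]-x'\wedge[x,\partial w].
\end{split}
\end{equation}
By Remark \ref{span}, the coroots $h_\delta$ allowed here span the Cartan subalgebra. There are three cases.

{\it Case 1: $\beta=\gamma$.} Then $\partial w=0$, and (\ref{cartan}) gives $e_\beta ab\wedge e_\beta b'\equiv-e_\beta b\wedge e_\beta ab'$. Moving the factors $a'$ and $a''$ one at a time gives the same congruence with the opposite sign. Every element of $I$ has the form $ab$, so all chains of this type are $\equiv0$.

{\it Case 2: $\beta\neq\gamma$ and $\beta+\gamma\notin\Phi$.} Again $\partial w=0$. Since $\beta,\gamma$ are linearly independent, a linear combination of the congruences (\ref{cartan}) gives $e_\beta ab\wedge e_\gamma b'\equiv0$.

{\it Case 3: $\beta+\gamma=\alpha\in\Phi$.} Write $[e_\beta,e_\gamma]=N_{\beta\gamma}e_\alpha$. The same linear combination shows that, for fixed $a$, the class of $e_\beta ab\wedge e_\gamma b'$ depends only on $bb'$. Any two elements of $I$ have a common non-zero factor $a\in I$ with cofactors in $I$, and $R$ is a domain. Hence the class of $N_{\beta\gamma}^{-1}e_\beta u\wedge e_\gamma u'$ depends only on $uu'$; call it $y_\beta(uu')$. Taking common factors again, we see that $y_\beta:I\to\cC_2/\partial\cC_3$ is additive. Moreover $\partial y_\beta(z)=e_\alpha z$.

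We claim that $y_\beta$ depends only on $\alpha$. Let $\delta$ be a root outside the span of $\alpha,\beta$ with $(\alpha,\delta)>0$. Then $\alpha-\delta$ is a root, and $\alpha+\delta$ is not, because $\Phi\neq G_2$. So (\ref{cartan}) says that $\alpha(h_\delta)N_{\beta\gamma}\,y_\beta$ is a rational multiple of $y_\delta$. Applying $\partial$, we get $y_\beta=y_\delta$. By Remark \ref{span} for $\alpha^\perp$, the roots $\delta$ with $(\alpha,\delta)>0$ do not all lie in one plane through $\alpha$. So such a $\delta$ exists for each $\beta$. Two such roots in different planes through $\alpha$ give the same map, by what was just shown, and two in the same plane can be compared with a third root outside it. This proves the claim.

The three cases show that $\partial:\cC_2/\partial\cC_3\to\cC_1$ is injective.
\end{proof}

\subsection{The action of the elementary group at a deep level}\label{sub:action}
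For a root $\alpha$, let $S_\alpha$ be the group with generators $x_\beta(a)$, where $\beta\neq\pm\alpha$ and $a\in I$, and with those relations (\ref{steinberg}) which take place in some $\U_\lambda(I)$ with $\lambda(\alpha)=0$. For such $\lambda$ we again have $\iota:\U_\lambda(I)\to S_\alpha$. The elements $x_{\pm\alpha}(r)$, $r\in R$, normalize all these groups $\U_\lambda(I)$. They therefore define automorphisms of $S_\alpha$, given on the generators by (\ref{conj}).

\begin{lemma}\label{elimination}
Let $\Pi\subset V$ be a subspace of dimension at most two.
\begin{enumerate}
\item $\St(I)$ is generated by the $x_\gamma(I)$ with $\gamma\notin\Pi$. So is $S_\alpha$, if $\alpha\in\Pi$.
\item The natural map $S_\alpha\to\St(I)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a root $\beta\in\Pi$, write $\beta=\gamma+\delta$ as in Remark \ref{span}, and apply (\ref{word}). If $\alpha\in\Pi$ and $\beta\neq\pm\alpha$, then $\alpha,\gamma,\delta$ are linearly independent. So some $\lambda$ vanishes on $\alpha$ and is positive on $\gamma$ and $\delta$, and (\ref{word}) holds in $S_\alpha$ too. Since $\sum p_i=\sum q_i=0$, and since any $\beta$ lies in a plane with $\alpha$, this also shows that $S_\alpha$ is perfect.

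(2) The map is onto by (1). For $a\in I$ define an automorphism $\varphi_\beta(a)$ of $S_\alpha$ as conjugation by $x_\beta(a)$ if $\beta\neq\pm\alpha$, and as the automorphism described above if $\beta=\pm\alpha$. We check that the $\varphi_\beta(a)$ satisfy (\ref{steinberg}).

Consider the relation attached to roots $\beta,\gamma$ (possibly equal), and let $\Pi$ be their span. If $\alpha\notin\Pi$, the relation holds in $S_\alpha$ itself. Suppose that $\alpha\in\Pi$, and let $\lambda$ vanish on $\Pi$. For each root $\varepsilon\in\Pi$, the automorphism $\varphi_\varepsilon(a)$ preserves $\iota(\U_\lambda(I))$ and acts on it as $x_\varepsilon(a)$ does in $G(R)$. This holds by definition if $\varepsilon=\pm\alpha$. Otherwise it holds because $x_\varepsilon(I)$ and $\U_\lambda(I)$ lie in $\U_{\lambda'}(I)$ for a form $\lambda'$ close to $\lambda$ with $\lambda'(\alpha)=0$. So the relation holds on all these subgroups $\iota(\U_\lambda(I))$, and by (1) they generate $S_\alpha$.

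Thus the conjugation action of $S_\alpha$ on itself factors through $\St(I)$. Hence $S_\alpha$ is a perfect central extension of $\St(I)$. Its kernel is a quotient of $H_2(\St(I),\Z)$, which vanishes by Lemma \ref{schur}.
\end{proof}

\begin{lemma}\label{action}
The group $E(R)$ acts on $\St(I)$ by automorphisms, in such a way that $x_\beta(r)$ acts on $x_\alpha(a)$ by (\ref{conj}) whenever $\alpha\neq-\beta$.
\end{lemma}

\begin{proof}
Let $x_\beta(r)$ act through the isomorphism $\St(I)\cong S_\beta$. Then (\ref{conj}) holds for $\alpha\neq\pm\beta$. For $\alpha=\beta$, write $\beta=\gamma+\delta$ and take $\lambda$ positive on $\gamma$ and $\delta$. The map $\iota$ on $\U_\lambda(I)$ commutes with the action of $x_\beta(r)$ on $x_\gamma(I)$ and on $x_\delta(I)$. By (\ref{word}), it does so on $x_\beta(I)$ as well.

A relation (\ref{steinberg}) of $\St(R)$ involves only roots in a subspace $\Pi$ of dimension at most two. The corresponding automorphisms act on $\iota(\U_\lambda(I))$, for $\lambda$ vanishing on $\Pi$, by conjugation in $G(R)$. By Lemma \ref{elimination}(1) they satisfy the relation. So $\St(R)$ acts on $\St(I)$.

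Remark \ref{semidirect} now gives a surjection $\St(R\oplus I)\to\St(I)\rtimes\St(R)$. The group $K_2(R)$ maps into $K_2(R\oplus I)$, which is central by Theorem \ref{known}(a). Therefore $K_2(R)$ acts trivially on $\St(I)$.
\end{proof}

\subsection{Return to a finite level}
We use the following standard presentation of $N(J)$ (cf. \cite{Ke}). The generators are symbols $(g,\alpha,a)$, with $g\in\St(\cO)$, $\alpha\in\Phi$ and $a\in J$. The relations are:
\begin{enumerate}
\item[(N1)] for each fixed $g$, the symbols $(g,\alpha,a)$ satisfy (\ref{steinberg});
\item[(N2)] for $r\in\cO$ and $\alpha\neq-\beta$,
\[(gx_\beta(r),\alpha,a)=\Big(\prod_{i,j>0}(g,i\beta+j\alpha,N_{\beta\alpha ij}r^ia^j)\Big)(g,\alpha,a).\]
\end{enumerate}
To see this, let $M$ be the group so presented, with $\St(\cO)$ acting by left multiplication on $g$. Remark \ref{semidirect} gives a map $\St(\cO\oplus J)\to M\rtimes\St(\cO)$, and $(g,\alpha,a)\mapsto gx_\alpha(0,a)g^{-1}$ defines its inverse.

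\subsection*{Words for the generators}
Fix a decomposition $\alpha=\gamma+\delta$ of each root, with its identity (\ref{word}). By Theorem \ref{known}(b), we may also fix an expression of each $g\in\Lambda$ as a product of $L$ root elements.

Let $m\in\cO$ be non-zero. For non-zero $a\in\cO$, let $\nu(a)$ be the largest $\nu\geq0$ with $a\in\nu!\,m^\nu\cO$, and put
\[t(a)=\mu!\,m^\mu,\qquad\mu=\lfloor\nu(a)/2\rfloor.\]
Both $t(a)$ and $a/t(a)$ lie in $\mu!\,m^\mu\cO$. For $a\in K\setminus\cO$ put $t(a)=1$.

We let $x_\beta(r)$ operate on formal words in letters $x_\alpha(a)$, $a\in K$, one letter at a time. A letter with $a=0$ is deleted. If $\alpha\neq-\beta$, we apply (\ref{conj}). If $\alpha=-\beta$, we first rewrite the letter by (\ref{word}), with $b=t(a)$ and $b'=a/t(a)$, and then apply (\ref{conj}) to each new letter. Letting the $L$ factors of $g$ operate in turn on $x_\alpha(a)$, we obtain a word $W_m(g,\alpha,a)$. Its length is bounded, and its value in $G(K)$ is $gx_\alpha(a)g^{-1}$. For $g\in\St(\cO)$ we use the word attached to the image of $g$ in $\Lambda$.

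Let $P(m,k)$ be the following assertion, where $J=k!\,m^k\cO$: for $a\in J$, all entries of the words $W_m(g,\alpha,a)$ lie in $m\cO$, and these words satisfy (N1) and (N2) in $\St(m\cO)$. It suffices to find $k$ such that $P(m,k)$ holds for all $m$.

\subsection*{Uniformity in the level}
Suppose that for each $i\geq1$ there is $m_i$ such that $P(m_i,i)$ fails. Fix a non-principal ultrafilter on the indices, and let $R$ be the ultrapower of $\cO$. It is a domain of characteristic zero. Put $m=(m_i)\in R$ and
\[I=\bigcap_{k\geq1}k!\,m^kR.\]
A non-zero $a=(a_i)$ lies in $I$ exactly when $\nu(a_i)$, computed with $m_i$, tends to infinity along the ultrafilter. In that case $t(a)=(t(a_i))$ and $a/t(a)$ lie in $I$. Given finitely many non-zero elements of $I$, take the one with the least $\nu$; its $t(a)$ divides all of them, with cofactors in $I$. Also $I$ is divisible, since $n\cdot k!$ divides $(nk)!$. So $I$ is deep.

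Choose for each $i$ a witness to the failure of $P(m_i,i)$. It consists of a kind of failure (an entry, (N1) or (N2)), at most two roots, and elements $g_i\in\Lambda$, $r_i\in\cO$ and $a_i,b_i\in i!\,m_i^i\cO$. On a set in the ultrafilter, the kind of failure, the roots, and the sequences of roots in all expressions and words involved do not depend on $i$. Hence $g=(g_i)$ lies in $E(R)$, and $a=(a_i)$, $b=(b_i)$ lie in $I$. Put $r=(r_i)$.

Each step in the construction of the words keeps the entries in $I$, and is a valid computation for the action of Lemma \ref{action}. So the limit of the words $W_{m_i}(g_i,\alpha,a_i)$ has entries in $I\subset mR$, and represents $g\cdot x_\alpha(a)$ in $\St(I)$. The same holds for the other words in the witness. These elements satisfy (N1), because $g$ acts by an automorphism. They satisfy (N2), because
\[(gx_\beta(r))\cdot x_\alpha(a)=g\cdot(x_\beta(r)\cdot x_\alpha(a)).\]
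The expressions chosen for $g_i$ and for $g_ix_\beta(r_i)$ are unrelated, so here it matters that $E(R)$ acts, and not only $\St(R)$.

Finally, $x_\alpha((z_i))\mapsto(x_\alpha(z_i))$ defines a homomorphism from $\St(I)$ to the ultraproduct of the groups $\St(m_i\cO)$. So for almost all $i$ the entries lie in $m_i\cO$ and the relation holds in $\St(m_i\cO)$. This contradicts the choice of the witnesses.\qed

\section{Proof of Theorem \ref{principal}}
In this section $\ell$ is a prime and cohomology has coefficients in $\F_\ell$. It is continuous cohomology for profinite groups. All bounds are independent of $\ell$. Recall that arithmetic groups are finitely presented and of type $FP_\infty$.

\subsection{Cohomology of the completions}
Let $\cG=G(\widehat\cO)=\prod_\fp G(\cO_\fp)$. For a non-zero ideal $J$, let $\cG(J)$ be its congruence subgroup of level $J$.

\begin{lemma}\label{profinite}
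The spaces $H^1(\cG(J))$ and $H^2(\cG(J))$ have bounded dimension, and
\[H^3(\cG(J))=B_J\oplus\bigoplus_{\fp\nmid\ell J}H^3(G(\cO/\fp)),\]
where $B_J$ comes from the factors above $\ell$ and has bounded dimension.
\end{lemma}

\begin{proof}
There are at most $[K:\Q]$ primes $\fp$ above $\ell$. A Sylow pro-$\ell$ subgroup of the factor at such a prime contains the congruence subgroup of level $\ell^2J\cO_\fp$ as a normal subgroup of index at most $\ell^C$. That subgroup is a uniform pro-$\ell$ group of bounded dimension, so by Lazard's theorem its cohomology is an exterior algebra on boundedly many generators. Applying the Hochschild--Serre spectral sequence to at most $C$ extensions with quotient $\Z/\ell$, we bound the cohomology of this factor in degrees $\leq3$.

For $\fp\nmid\ell$, the factor has no cohomology in positive degrees if $\fp\mid J$, and it has the cohomology of $G(\cO/\fp)$ otherwise. Now use Theorem \ref{known}(d) and the K\"unneth formula.
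\end{proof}

Put $E=E(J)$. It has finite index in $\Lambda$ by Theorem \ref{tits}. Over a local ring, a congruence subgroup is normally generated by its root elements. So the closure of $E$ in $\cG$ is $\cG(J)$. By Theorem \ref{known}(c), the index of $E$ in $\Lambda(J)$ is bounded, and $\widehat E$ is a central extension of $\cG(J)$ by a finite cyclic group. The Hochschild--Serre spectral sequence and Lemma \ref{profinite} show that the inflation maps
\begin{equation}\label{inflation}
H^j(\cG(J))\to H^j(\widehat E),\qquad H^j(\cG)\to H^j(\widehat\Lambda)\qquad(j\leq3)
\end{equation}
have kernels and cokernels of bounded dimension.

\begin{lemma}\label{generators}
The group $E$ has boundedly many generators.
\end{lemma}

\begin{proof}
The group $\cG(J)$ is the product of a quotient of $\widehat\Lambda$ and a pronilpotent group. By Lemma \ref{profinite}, the Sylow subgroups of the latter have boundedly many generators. Hence every finite quotient of $E$ has boundedly many generators. The subgroup $F$ generated by the $x_\alpha(J)$ needs at most $|\Phi|[K:\Q]$ generators, and has finite index by Theorem \ref{tits}. Add lifts of generators of the quotient of $E$ by the normal core of $F$.
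\end{proof}

\subsection{The second cohomology and the lower bound}
Let $\cH$ be the direct limit of $H^2(\Gamma')$ over the finite index normal subgroups $\Gamma'$ of $\Lambda$. The corresponding limit of $H^1(\Gamma')$ is zero. So, for $\Gamma$ of finite index in $\Lambda$, the limit of the Hochschild--Serre spectral sequences gives an exact sequence
\begin{equation}\label{exact}
0\to H^2(\widehat\Gamma)\to H^2(\Gamma)\to\cH^\Gamma\xrightarrow{\ \tau_\Gamma\ }H^3(\widehat\Gamma)\to H^3(\Gamma),
\end{equation}
which is compatible with restriction to subgroups.

\begin{lemma}\label{second}\
\begin{enumerate}
\item $\dim H^2(E)^\Lambda\leq\omega(J)+C$.
\item If $\ell=2$ and $\Gamma$ has finite index in $\Lambda(\fa)$, then $\dim H^2(\Gamma)\geq\omega(\fa)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_\Gamma$ be the kernel of $H^3(\widehat\Lambda)\to H^3(\widehat\Gamma)$, and let $Y_\Gamma=\tau_\Lambda^{-1}(Z_\Gamma)\subset\cH^\Lambda$. By (\ref{exact}) for $\Gamma$, the space $Y_\Gamma$ is the intersection of $\cH^\Lambda$ with the image of $H^2(\Gamma)$. By (\ref{exact}) for $\Lambda$,
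\[\dim Z_\Gamma-\dim H^3(\Lambda)\leq\dim Y_\Gamma\leq\dim Z_\Gamma+\dim H^2(\Lambda).\]

(1) The space $H^2(E)^\Lambda$ maps to $Y_E$, with kernel inside $H^2(\widehat E)$, whose dimension is bounded. By Lemma \ref{profinite} and Theorem \ref{known}(d), the kernel of $H^3(\cG)\to H^3(\cG(J))$ has dimension at most $\omega(J)+C$. By (\ref{inflation}) the same bound, with a larger $C$, holds for $Z_E$. Finally, $\dim H^2(\Lambda)$ is at most the number of relations of a fixed presentation of $\Lambda$.

(2) For each odd prime $\fp\mid\fa$, the summand $H^3(G(\cO/\fp))$ of $H^3(\cG)$ has dimension one, and it restricts to zero on $\widehat\Gamma$. By (\ref{inflation}), $\dim Z_\Gamma\geq\omega(\fa)-C$. Since $\dim H^2(\Gamma)\geq\dim Y_\Gamma$, we are done.
\end{proof}

The second cohomology of a group injects into that of any presentation complex. So every presentation of $\Gamma$ has at least $\dim H^2(\Gamma,\F_2)$ relations, and Theorem \ref{principal}(2) follows.

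\subsection{The upper bound}
Say that a group has a $(d,r)$-{\it presentation} if it can be presented with at most $d$ generators and at most $r$ relations. We use the usual presentation of an extension. It shows that a group with a subnormal series of length $s$, whose factors have bounded presentations, has an $(O(s),O(s^2))$-presentation. We also need the following variant.

\begin{lemma}\label{assembly}
Let $E$ be a normal subgroup of $\Gamma$ generated by $d$ elements. Suppose that the inclusion factors as $E\xrightarrow{\sigma}P\xrightarrow{\pi}\Gamma$, that $P$ has a $(d_1,r_1)$-presentation, and that $\Gamma/E$ has a $(d_2,r_2)$-presentation. Then $\Gamma$ has a $(d_1+d_2,\ r_1+r_2+d_1+2dd_2)$-presentation.
\end{lemma}

\begin{proof}
Let $a_i$ be the generators of $E$, and let $\bar y_j\in\Gamma$ lift the generators of $\Gamma/E$. For each generator $z$ of $P$ write $\pi(z)=w_z(\bar y)u_z$ with $u_z\in E$. Let $\widetilde\Gamma$ be the free product of $P$ and the free group on letters $y_j$, modulo the relations
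\[y_j^{\pm1}\sigma(a_i)y_j^{\mp1}=\sigma(\bar y_j^{\pm1}a_i\bar y_j^{\mp1}),\qquad\rho(y)=\sigma(\rho(\bar y)),\qquad z=w_z(y)\sigma(u_z),\]
where $\rho$ runs over the relators of $\Gamma/E$. There is an obvious map $\widetilde\Gamma\to\Gamma$. By the third family, $\widetilde\Gamma$ is generated by the $y_j$ and the image of $\sigma(E)$. By the first, this image is normal, and it maps isomorphically onto $E$ because $\pi\sigma$ is the inclusion. By the second, the quotient maps isomorphically onto $\Gamma/E$. So $\widetilde\Gamma\cong\Gamma$.
\end{proof}

\subsection*{Proof of Theorem \ref{principal}(1)}
Let $h$ be the class number of $K$, and write $\fa^h=m\cO$. Take $k$ and $J=k!\,\fa^{hk}$ as in Theorem \ref{lifting}, with the resulting map $\psi:N(J)\to\St(m\cO)$. Then $\omega(J)\leq\omega(\fa)+C$. Put $E=E(J)$, and let $A$ be the kernel of $N(J)\to E$.

We first bound the number of generators of $A$. By Theorem \ref{known}(a), the perfect group $\St(\cO\oplus J)$ is a central extension of $D=E\rtimes\Lambda$ by $K_2(\cO\oplus J)$. Hence $K_2(\cO\oplus J)$, which contains $A$, is a quotient of the finitely generated abelian group $H_2(D,\Z)$. So $A$ is generated by at most $\max_\ell\dim H^2(D)$ elements. Now
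\[\dim H^2(D)\leq\dim H^2(\Lambda)+\dim H^1(\Lambda,H^1(E))+\dim H^2(E)^\Lambda.\]
The first term is bounded, and so is the second, by Lemma \ref{generators}. By Lemma \ref{second}(1), $A$ is generated by at most $\omega(\fa)+C$ elements.

There are boundedly many distinct groups $\U_\lambda(m\cO)$, and each has a subnormal series of bounded length with cyclic factors. The group $\St(m\cO)$ is their free product modulo the identification of the different copies of each $x_\alpha(mb)$, where $b$ runs over a $\Z$-basis of $\cO$. So $\St(m\cO)$ has a bounded presentation. Let $P$ be its quotient by the normal closure of $\psi(A)$. Then $P$ has a $(C,\omega(\fa)+C)$-presentation, and the inclusion of $E=N(J)/A$ in $\Lambda(\fa)$ factors through $P$.

It remains to consider $\Lambda(\fa)/E$. In the series
\[\Lambda(\fa)\supset\Lambda(\fa^2)\supset\dots\supset\Lambda(\fa^{hk})\supset\Lambda(J)\supset E,\]
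the last two factors have bounded order, and the others are abelian with boundedly many generators. So $\Lambda(\fa)/E$ has a bounded presentation. Lemmas \ref{generators} and \ref{assembly} complete the proof.\qed

\section{Proof of Theorem \ref{general}}

\subsection{The upper bound}
Let $\Gamma$ have index $v\geq16$ in $\Lambda$. Its closure in $\cG$ has index at most $v$. By the comparison of level and index (\cite{Lu}; see \cite[\S6.1]{LSe}), this closure contains $\cG(m\cO)$ for a positive integer $m\leq v^C$. By Theorem \ref{known}(c), the normal subgroup $\Gamma_1=\Gamma\cap\Lambda(m\cO)$ of $\Gamma$ has bounded index in $\Lambda(m\cO)$. Write $m=\prod p^{e_p}$ and put
\[s=1+\sum_{p\mid m}(1+\log_2e_p).\]
Since $2e\leq(e+1)^2$, the classical bound for the number of divisors of $m$ gives $s=O(\log v/\log\log v)$. By Theorem \ref{principal}(1) and the Reidemeister--Schreier method, $\Gamma_1$ has an $(O(1),O(s))$-presentation.

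The group $\Gamma/\Gamma_1$ embeds in $\GL_n(\Z/m)$ for a fixed $n$. So it has a normal series with one factor for each $p\mid m$, and that factor is a subgroup of $\GL_n(\Z/p^{e_p})$. Filter it by the levels $p,p^2,p^4,\dots$. We get at most $1+\log_2e_p$ abelian factors, each with at most $n^2$ generators, and a subgroup of $\GL_n(\F_p)$ on top.

By Larsen and Pink \cite[Theorem 0.2]{LP}, a subgroup of $\GL_n(\F_p)$ has a normal series with four factors: a $p$-group, an abelian group of order prime to $p$, a direct product of simple groups of Lie type in characteristic $p$, and a group of order bounded in terms of $n$. A Sylow $p$-subgroup has order at most $p^{n^2}$. This bounds the composition length of the first factor and the number of simple groups in the third. The second factor lifts to $\GL_n(\F_p)$ by the Schur--Zassenhaus theorem, so it has at most $n$ generators. By \cite{GKKL}, all finite simple groups of Lie type, except possibly the Ree groups ${}^2G_2(3^j)$, have presentations with an absolutely bounded number of generators and relations. The Ree groups occur only for $p=3$, and then their order is bounded.

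Therefore $\Gamma/\Gamma_1$ has a subnormal series of length $O(s)$ whose factors have bounded presentations. It follows that $\Gamma/\Gamma_1$, and then $\Gamma$, has an $(O(s),O(s^2))$-presentation.

\subsection{Sharpness}
Let $m$ be the product of the first $s$ odd primes. Let $\mathrm{B}$ be a Borel subgroup scheme of $G$, and let $\Gamma$ be the inverse image of $\mathrm{B}(\cO/m\cO)$ in $\Lambda$. Its index $v$ tends to infinity with $s$, and $\log v=O(\log m)=O(s\log s)$. Hence $s\geq c\log v/\log\log v$ for large $s$.

The closure $\overline\Gamma$ of $\Gamma$ in $\cG$ is a direct product over the rational primes. Each of the $s$ factors at primes dividing $m$ maps onto $\Z/2$, through the torus of $\mathrm{B}$. By the K\"unneth formula, $\dim H^2(\overline\Gamma,\F_2)\geq\binom s2$. By Theorem \ref{known}(c), inflation to $H^2(\widehat\Gamma,\F_2)$ has a kernel of dimension at most one. By (\ref{exact}), $H^2(\widehat\Gamma,\F_2)$ injects into $H^2(\Gamma,\F_2)$. So every presentation of $\Gamma$ has at least $\binom s2-1$ relations, which is at least $c(\log v/\log\log v)^2$ for large $s$.\qed

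\end{document}
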